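\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\conv}{conv}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\uE}{\underline{E}}

\title{\textbf{Fulton's conjecture for the quantum cohomology of flag varieties and the GL$(n)$ five vertex model}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We extend Fulton's conjecture from Littlewood--Richardson coefficients to all classical and quantum Schubert structure constants of type A flag varieties. A structure constant equals one if and only if it equals one after each site of the GL$(n)$ five vertex chain is replaced by a block of $m$ sites. We also characterize the constants equal to one as extreme points of a convex set, and we construct the unique rational curve by a sequence of linear operations that does not depend on $m$.
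\end{abstract}

\tableofcontents

\section{Introduction}

The quantum cohomology of Grassmannians is realized by the asymmetric five vertex spin chain \cite{GK}. Guo \cite{Guo} showed that the Bethe Ansatz equations of its GL$(n)$ version give the ring relations for the flag variety $\Fl(k_{n-1},\dots,k_1;N)$. The Schubert structure constants are much less well understood than the relations. Hodges and Yin \cite{HY} and Lam \cite{Lam} recently found positive rules for the classical constants, but we know of no comparable rule in general degree.

For Grassmannians, one of the basic structural facts is Fulton's conjecture: $c_{\lambda\mu}^{\nu}=1$ implies $c_{m\lambda,m\mu}^{m\nu}=1$ for all $m$. Knutson, Tao and Woodward \cite{KTW} proved it with honeycombs. Geometric proofs are due to Belkale \cite{B07} and Ressayre \cite{R11}, and a version for quivers appears in \cite{DW}. Belkale, Kumar and Ressayre \cite{BKR} generalized it to a statement about invariants of Levi subgroups, for the special class of Levi-movable intersections, and \cite{BK} treats the quantum analogue of that class. In type A, the classical Levi-movable constants are products of Littlewood--Richardson coefficients \cite{KP}. Here we prove Fulton's conjecture for arbitrary structure constants of type A flag varieties, in every degree.

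The scaling that we use is easiest to describe on the spin chain. As in \cite{Guo}, Schubert classes $\sigma_w$ correspond to natural basis vectors, that is, to words $w\in\{0,\dots,n-1\}^N$ with exactly $k_j$ letters $\geq j$. Let $w[m]$ be the word obtained by repeating each letter $m$ times, so that $120[2]=112200$. It indexes a Schubert class of $\Fl(mk_{n-1},\dots,mk_1;mN)$. For a Grassmannian, this replaces each box of a Young diagram by an $m\times m$ square. It differs from the scalings for which Pak and Robichaux \cite{PR} disproved saturation.

Fix $s\geq 3$ words $w^1,\dots,w^s$ and a degree $d\in\mathbb{Z}_{\geq0}^{n-1}$, and set
\begin{equation}\label{Cm}
C(m)=\text{the coefficient of } q^{md}\,[\mathrm{pt}] \text{ in } \sigma_{w^1[m]}*\cdots*\sigma_{w^s[m]}.
\end{equation}
For $s=3$ these are the quantum Schubert structure constants, and for $d=0$ they are classical intersection numbers. We prove the following.
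\begin{itemize}
\item $C(1)=1$ if and only if $C(m)=1$ for all $m$, if and only if $C(m)=1$ for some $m$ (Theorems \ref{fulton} and \ref{extreme}). If $C(1)\geq 2$, then $C(m)>C(1)^m$ for all $m\geq2$ (Corollary \ref{growth}).
\item $C(1)=1$ if and only if the class of the Schubert problem is an extreme point of the convex hull of the classes of flags of subsheaves of a general parabolic bundle (Theorem \ref{extreme}).
\item If $C(1)=1$, the unique rational curve counted by $C(m)$ is obtained by taking, finitely many times, the common kernel of all homomorphisms to a fixed object. Neither these objects nor their number depends on $m$ or on the general reference flags (Theorem \ref{fulton}).
\end{itemize}
To our knowledge these statements are new for flag varieties already when $d=0$. The second is an analogue of Fei's description of the vertices of Newton polytopes of $F$-polynomials \cite{Fei}. The third is in the spirit of the explicit solution of multiplicity one problems on Grassmannians in \cite{BCDLT}. We do not obtain a counting rule for the general quantum structure constant.

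The proof is geometric. It starts, as \cite{B07,BKR} do, from the fact that the incidence variety of a multiplicity one problem is birational to the space of reference flags. The new difficulty is that flags are naturally objects of a category with nonzero $\Ext^2$. Rigidity of an object in such a category does not formally pass to direct sums of copies of it. We overcome this by an induction in which each auxiliary object is again a quotient of the ambient bundle (Proposition \ref{key}).

Sec.~\ref{sec:flags} sets up the flag schemes. Sec.~\ref{sec:rigid} proves a rigidity statement for $m=1$, and Sec.~\ref{sec:fulton} extends it to all $m$. Sec.~\ref{sec:extreme} treats extreme points and the converse. The standard results that we use are stated in the appendix as (A1)--(A5). We work over $\C$.

\section{Flag schemes of parabolic bundles}\label{sec:flags}

Assume $0<k_{n-1}<\dots<k_1<N$, and fix distinct points $x_1,\dots,x_s\in\mathbb{P}^1$. Let
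\[
Y_m=\Fl(m,2m,\dots,(N-1)m;mN)^s .
\]
A point $y\in Y_m$ consists of flags $F^a_\bullet$ with $\dim F^a_p=mp$. Let $X_m^\circ$ be the variety of pairs $(y,f)$, where $f:\mathbb{P}^1\to\Fl(mk_{n-1},\dots,mk_1;mN)$ has degree $md$ and
\begin{equation}\label{cell}
\dim\big(f(x_a)_i\cap F^a_p\big)=m\cdot\#\{t>N-p:\ w^a_t\geq n-i\}
\qquad\text{for all } a,i,p.
\end{equation}
Eq.~\eqref{cell} says that $f(x_a)$ lies in the Schubert cell of $w^a[m]$, for any complete flag refining $F^a_\bullet$. The variety $X_m^\circ$ is a fibre bundle with irreducible fibres over the space of maps $f$. By (A1) it is irreducible, and
\[
C(m)=\deg (X_m^\circ\to Y_m).
\]
Here the degree is taken to be zero unless the map is dominant and generically finite.

Let $\X$ be the weighted projective line with weight $N$ at each $x_a$. By (A2), each $y\in Y_m$ defines a vector bundle $E_y$ on $\X$, namely the trivial bundle of rank $mN$ with the filtration $F^a_\bullet$ at $x_a$.

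A \emph{chain} is a diagram $M=(M_1\to\dots\to M_{n-1})$ of coherent sheaves on $\X$. Chains form an abelian category, whose Euler form we denote by $\chi$. The class of a chain lies in $K_0(\X)^{n-1}$. We write $\uE_y$ for the constant chain $E_y=\dots=E_y$. A subchain $V\subset\uE_y$ is a flag of subsheaves. For such a flag we put $V_0=0$, $V_n=E_y$ and $Q=\uE_y/V$.

\begin{lem}\label{ext}
For chains $L,M$ we have $\Ext^{k}(L,M)=0$ for $k\geq3$. If all maps of $L$ are injective, or all maps of $M$ are surjective, then also $\Ext^2(L,M)=0$. For a flag of subsheaves $V$,
\begin{equation}\label{euler}
\chi(V,M)=\sum_{i=1}^{n-1}\chi(V_i/V_{i-1},M_i).
\end{equation}
\end{lem}
\begin{proof}
There is a long exact sequence (cf.\ \cite{GoK})
\begin{equation}\label{les}
\cdots\to\Ext^k(L,M)\to\bigoplus_{i=1}^{n-1}\Ext^k(L_i,M_i)\xrightarrow{\ \delta_k\ }\bigoplus_{i=1}^{n-2}\Ext^k(L_i,M_{i+1})\to\Ext^{k+1}(L,M)\to\cdots,
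\end{equation}
where $\delta_k$ is the difference of the two composition maps. It gives Eq.~\eqref{euler}. Since $\Ext^{\geq2}$ vanishes for sheaves on $\X$, it also gives the first claim and $\Ext^2(L,M)=\operatorname{coker}\delta_1$. If $L_i\to L_{i+1}$ is injective, then $\Ext^1(L_{i+1},M_{i+1})\to\Ext^1(L_i,M_{i+1})$ is onto. If $M_i\to M_{i+1}$ is surjective, then $\Ext^1(L_i,M_i)\to\Ext^1(L_i,M_{i+1})$ is onto. Under either hypothesis $\delta_1$ is onto by triangularity.
\end{proof}

Let $\pi:\mathcal F_m\to Y_m$ be the relative flag scheme of all pairs $z=(y,V)$ with $V\subset\uE_y$. The part with a given class $[V]$ is projective, by (A3). We write $Q_z$ for the quotient chain at $z$. Direct sums give morphisms between these schemes, in particular a morphism $\mathcal F_1\to\mathcal F_m$, $z\mapsto z^{\oplus m}$.

A map $f$ as above is a flag of subbundles of $E_y$. Fixing its ranks, its degree and the numbers \eqref{cell} amounts to fixing its class. That class is $m\gamma$, where $\gamma\in K_0(\X)^{n-1}$ depends only on $(w^1,\dots,w^s,d)$. Let $X_m\subset\mathcal F_m$ be the part with $[V]=m\gamma$. Then $X_m^\circ$ is the open subset of $X_m$ on which all $V_i/V_{i-1}$, $1\leq i\leq n$, are locally free.

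\begin{lem}\label{smooth}
Let $z=(y,V)\in\mathcal F_m$ and $Q=Q_z$.
\begin{enumerate}
\item[(i)] $\mathcal F_m$ is smooth at $z$, of dimension $\dim Y_m+\chi(V,Q)$. The tangent space to the fibre of $\pi$ is $\Hom(V,Q)$, and $\pi$ is smooth at $z$ if and only if $\Ext^1(V,Q)=0$.
\item[(ii)] The Kodaira--Spencer map $T_z\mathcal F_m\to\Ext^1(Q,Q)$ is surjective.
\item[(iii)] $X_m^\circ$ is dense in $X_m$. Hence $X_m$ is irreducible and $C(m)=\deg(X_m\to Y_m)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathfrak F_r$ be the stack of filtered coherent sheaves $V_1\subset\dots\subset V_r$ on $\X$. Since $\Ext^2$ vanishes on $\X$, the stack $\mathfrak F_1$ is smooth, of dimension $-\chi(G,G)$ at $G$. For the same reason the map
\begin{equation}\label{stack}
\mathfrak F_r\to\mathfrak F_1\times\mathfrak F_{r-1},\qquad V_\bullet\mapsto (V_1,\,V_\bullet/V_1),
\end{equation}
whose fibres are stacks of extensions, is smooth of relative dimension $-\chi(V_r/V_1,V_1)$. The map $Y_m\to\mathfrak F_1$ is a $\mathrm{GL}(mN)$-torsor over an open substack, so it is smooth. By base change, $\mathcal F_m=Y_m\times_{\mathfrak F_1}\mathfrak F_n\to\mathfrak F_n$ is smooth.

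(i) It follows that $\mathcal F_m$ is smooth. With $G_i=V_i/V_{i-1}$, its dimension at $z$ exceeds $\dim Y_m$ by
\[
\chi(E_y,E_y)-\sum_{i\geq j}\chi(G_i,G_j)=\sum_{i<j}\chi(G_i,G_j)=\chi(V,Q).
\]
The description of the tangent space to the fibre is the usual one for Quot schemes. The cokernel of $d\pi$ therefore has dimension $\dim\Hom(V,Q)-\chi(V,Q)$, which is $\dim\Ext^1(V,Q)$ by Lemma \ref{ext}.

(ii) An element of $\Ext^1(Q,Q)$ is a first order deformation of the chain $Q$. Since the maps of $Q$ are surjective, this is the same as a first order deformation of the filtered sheaf $V_\bullet/V_1\in\mathfrak F_{n-1}$. It lifts to $\mathcal F_m$ because $\mathcal F_m\to\mathfrak F_{n-1}$ is smooth.

(iii) By \eqref{stack}, the map $X_m\to(\mathfrak F_1)^n$ recording the $G_i$ is smooth, and hence open. Each $G_i$ has the class of a nonzero vector bundle $B$. So it suffices to show that every nonempty open substack of sheaves of class $[B]$ contains a vector bundle.

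Choose in it a sheaf $G'\oplus T$, with $G'$ locally free and $T$ torsion of minimal length. A nonsplit extension of $T$ by $G'$ would degenerate to $G'\oplus T$ and have shorter torsion. Hence $\Ext^1(T,G')=0$, and the same holds for each composition factor of $T$. By (A2), $T$ omits at least one simple sheaf at every point. If $T\neq0$, this gives $\chi(T,B)=\chi(T,T)>0$, again by (A2). But $\chi(T,B)=-\dim\Ext^1(T,B)\leq0$. Thus $T=0$.
\end{proof}

\section{Rigidity of the quotient chain}\label{sec:rigid}

In this section and the next we assume that $C(1)=1$. Then $X_1\to Y_1$ is a birational morphism of smooth projective varieties. It is an isomorphism over an open set $U\subset Y_1$ whose complement has codimension at least two, and in particular
\begin{equation}\label{const}
H^0(U,\mathcal O_U)=\C .
\end{equation}
For $y\in U$, let $S_y\subset\uE_y$ be the unique subchain of class $\gamma$, and put $Q_y=\uE_y/S_y$. Write $L\perp M$ if $\Ext^k(L,M)=0$ for all $k\geq0$. Lemmas \ref{ext} and \ref{smooth} give
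\begin{equation}\label{perp}
S_y\perp Q_y\qquad(y\in U).
\end{equation}
Define $\theta(M)=\chi(S_y,M)$. This additive function does not depend on $y$.

We now pass from chains to modules in order to use King's moduli spaces. Let $\mathcal T$ be the tilting bundle of (A4), twisted by $\mathcal O_{\mathbb P^1}(-t)$. Put
\[
\Phi(M)=\big(\Hom(\mathcal T,M_1)\to\dots\to\Hom(\mathcal T,M_{n-1})\big).
\]
This is a module over a finite dimensional algebra $A$ given by an acyclic quiver with relations. Call $M$ \emph{regular} if $\Ext^1(\mathcal T,M_i)=0$ for all $i$. Quotients of regular chains are regular. By (A4) and \eqref{les}, on regular chains $\Phi$ is exact, fully faithful and preserves all $\Ext$ groups, and its image is closed under submodules. We regard $\theta$ as a linear function of dimension vectors, so that $\theta(\Phi(M))=\theta(M)$ for regular $M$.

We take $t$ so large that the following hold.
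\begin{itemize}
\item[(a)] All $S_y$ with $y\in U$, and all $\uE_y$ with $y\in Y_m$ and $m\geq1$, are regular.
\item[(b)] If $K$ is a nonzero chain with $\Phi(K)=0$, then $\theta(K)<0$.
\end{itemize}
Condition (a) can be met because the $S_y$ form a bounded family, and every $E_y$ is an iterated extension of the finitely many parabolic line bundles with trivial underlying bundle.

For (b), the equality $\Hom(\mathcal T,K_i)=0$ forces $K_i$ to be a vector bundle whose underlying bundle $\bar K_i$ on $\mathbb P^1$ has $H^0(\bar K_i(t))=0$. Hence $\deg\bar K_i\leq-(t+1)\rk K_i$. Let $G$ be a vector bundle with the class of $(S_y)_i/(S_y)_{i-1}$. Parabolic homomorphisms form a subsheaf of finite colength in $\mathcal Hom(\bar G,\bar K_i)$, so
\[
\chi(G,K_i)\leq\chi(\bar G,\bar K_i)\leq-\rk K_i\,\big(t\rk G+\deg\bar G\big).
\]
For $t>|\deg\bar G|$ this is negative whenever $K_i\neq0$. Now (b) follows from Eq.~\eqref{euler}.

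\begin{lem}\label{compare}
Let $M$ be a regular chain with $S_y\perp M$ for some $y\in U$. Then $\Phi(M)$ is $\theta$-semistable. Every submodule on which $\theta$ vanishes equals $\Phi(M')$ for a regular subchain $M'\subset M$, and we have $S_y\perp M'$ and $S_y\perp M/M'$.
\end{lem}
\begin{proof}
For a subchain $M'\subset M$ we have $\Hom(S_y,M')=0$. By Lemma \ref{ext}, $\theta(M')=-\dim\Ext^1(S_y,M')\leq0$, with equality if and only if $S_y\perp M'$.

A submodule of $\Phi(M)$ has the form $\Phi(L)$ with $L$ regular, and its inclusion comes from a map $L\to M$. Let $K$ and $M'$ be the kernel and image of this map. Then $\Phi(K)=0$, so (b) gives $\theta(L)=\theta(K)+\theta(M')\leq0$. Equality forces $K=0$ and $S_y\perp M'$. The long exact sequence then gives $S_y\perp M/M'$.
\end{proof}

\begin{prop}\label{rigid}
The stable factors of the semistable module $\Phi(Q_y)$ do not depend on $y\in U$.
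\end{prop}
\begin{proof}
The spaces of $\Phi(S_y)$ and $\Phi(Q_y)$ at a vertex $v$ of the quiver form vector bundles $\mathsf S_v$ and $\mathsf Q_v$ on $U$. A finite projective bimodule resolution of $A$ gives a bounded complex on $U\times U$ that computes $\Ext^\bullet(S_y,Q_{y'})$ at $(y,y')$. Its terms are direct sums of bundles $\mathsf S_u^\vee\boxtimes\mathsf Q_v$. The inverse of its determinant therefore has the form $\mathcal L'\boxtimes\mathcal L$, where
\[
\mathcal L=\bigotimes_v(\det\mathsf Q_v)^{-\theta_v}
\]
and the $\theta_v$ are the coefficients of $\theta$.

At every point the complex has Euler characteristic zero and cohomology only in degrees $0$ and $1$. Locally it is thus quasi-isomorphic to a square matrix. The determinants of these matrices define a section $\Delta$ of $\mathcal L'\boxtimes\mathcal L$, which is nonzero exactly where $S_y\perp Q_{y'}$.

By Eq.~\eqref{perp}, $\Delta$ vanishes nowhere on the diagonal, so $\mathcal L'\cong\mathcal L^{-1}$. For fixed $y_0\in U$, the restriction $\Delta(\,\cdot\,,y_0)$ is then a nonzero section of $\mathcal L^{-1}$. Multiplication by its $r$th power embeds $H^0(U,\mathcal L^r)$ in $H^0(U,\mathcal O_U)$. By Eq.~\eqref{const}, $\dim H^0(U,\mathcal L^r)\leq1$ for all $r\geq1$. By (A5), some $\mathcal L^r$ is the pullback of a very ample line bundle under the classifying map from $U$ to the moduli space of semistable modules. That map is therefore constant.
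\end{proof}

By Lemma \ref{compare}, these stable factors are the modules $\Phi(P)$, where $P$ runs over a finite set $\mathcal P$ of regular chains. Applying the lemma along a Jordan--H\"older filtration also gives
\begin{equation}\label{SP}
S_y\perp P\qquad\text{for all } y\in U,\ P\in\mathcal P .
\end{equation}

\begin{remark}
It matters that $\Delta$ depends on two independent points. In degree zero, a determinant of the same kind, with two independent Borel actions, underlies Lam's rule \cite{Lam}.
\end{remark}

\section{Deformations of direct sums and Fulton's conjecture}\label{sec:fulton}

We now show that no new stable factors appear when $Q_y^{\oplus m}$ is deformed. Define open subschemes
\begin{align*}
\mathcal A_m&=\{z\in\mathcal F_m:\ S_y\perp Q_z\text{ for some }y\in U\},\\
\mathcal B&=\{z=(y,V)\in\mathcal F_1:\ y\in U\text{ and }S_y\perp Q_z\}.
\end{align*}
All classes $[V]$ are allowed here. By Lemma \ref{smooth} both schemes are smooth, so their connected components are irreducible. If $Z$ is a connected component of $\mathcal B$, then $z\mapsto z^{\oplus m}$ maps $Z$ into a single connected component of $\mathcal A_m$, which we call $Z_m$.

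Given $P_1,\dots,P_\ell\in\mathcal P$, not necessarily distinct, we say that $z\in\mathcal A_m$ has \emph{type} $(P_1,\dots,P_\ell)$ if there is a filtration
\begin{equation}\label{type}
0=Q^{(0)}\subset Q^{(1)}\subset\dots\subset Q^{(\ell)}=Q_z,
\qquad Q^{(j)}/Q^{(j-1)}\cong P_j^{\oplus m}.
\end{equation}

\begin{lem}\label{closed}
The points of a given type form a closed subset of $\mathcal A_m$.
\end{lem}
\begin{proof}
By Lemma \ref{compare}, a filtration \eqref{type} is the same as a filtration of $\Phi(Q_z)$ with subquotients $\Phi(P_j)^{\oplus m}$. The filtrations by submodules with these dimension vectors form a projective scheme over $\mathcal A_m$. All their subquotients are semistable, since $\theta$ vanishes on each member. By (A5), the locus where the subquotients are isomorphic to $\Phi(P_j)^{\oplus m}$ is closed. Hence so is its image.
\end{proof}

\begin{lem}\label{factors}
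If $z\in\mathcal B$, then every stable factor of $\Phi(Q_z)$ is $\Phi(P)$ for some $P\in\mathcal P$.
\end{lem}
\begin{proof}
Let $z=(y,V)$. The map $S_y\to Q_z$ is zero, so $S_y\subset V$ and there is a surjection $Q_y\to Q_z$. The image of the map of semistable modules $\Phi(Q_y)\to\Phi(Q_z)$ has $\theta=0$. By Lemma \ref{compare} it is $\Phi(M')$ for a regular subchain $M'\subset Q_z$. Full faithfulness shows that $Q_y\to Q_z$ factors through $M'$, so $M'=Q_z$. Thus $\Phi(Q_z)$ is a semistable quotient of $\Phi(Q_y)$.
\end{proof}

\begin{prop}\label{key}
For every connected component $Z$ of $\mathcal B$ there is a sequence $(P_1,\dots,P_\ell)$ in $\mathcal P$ such that, for every $m\geq1$, all points of $Z_m$ have type $(P_1,\dots,P_\ell)$.
\end{prop}
\begin{proof}
We use induction on $\dim\Phi(Q_z)$, which is constant on $Z$. If it is zero, the quotient chain vanishes on each $Z_m$ and we take the empty sequence. Assume that it is positive.

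\emph{Step 1: a subchain without extensions.} By Lemma \ref{factors}, the finitely many closed sets $\{z:\Hom(P,Q_z)\neq0\}$ with $P\in\mathcal P$ cover $Z$. As $Z$ is irreducible, one of them is all of $Z$. Fix the corresponding $P$. Over a dense open subset of $Z$, the spaces $\Hom(P,Q_z)$ form a vector bundle compatible with base change. Choose $z=(y,V)$ in this subset, put $Q=Q_z$, and choose $0\neq\phi\in\Hom(P,Q)$. Then $\phi$ extends to a neighbourhood of $z$. Since $\Phi(P)$ is stable, $\Phi(\phi)$ is injective, and Lemma \ref{compare} shows that $\phi$ is injective.

Consider the exact sequence
\[
\Ext^1(Q,Q)\xrightarrow{\ \phi^*\ }\Ext^1(P,Q)\longrightarrow\Ext^2(Q/\phi(P),Q).
\]
The last term vanishes by Lemma \ref{ext}, because the maps of $Q$ are surjective. So $\phi^*$ is onto. On the other hand, $\phi$ extends along every tangent vector of $\mathcal F_1$ at $z$, so $\phi^*$ kills every Kodaira--Spencer class. By Lemma \ref{smooth}(ii), $\phi^*=0$. Using Lemma \ref{ext} once more, we obtain
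\begin{equation}\label{vanish}
\Ext^k(P,Q)=0\qquad\text{for all }k\geq1.
\end{equation}

\emph{Step 2: a smaller problem.} Let $V'\subset\uE_y$ be the preimage of $\phi(P)$, and let $z'=(y,V')$. Then $Q_{z'}=Q/\phi(P)$, and $z'\in\mathcal B$ by Eq.~\eqref{SP}. Let $Z'$ be its component. By induction there is a sequence $(P_2,\dots,P_\ell)$ that is a type of every point of every $Z'_m$.

\emph{Step 3: deforming the direct sum.} By Eq.~\eqref{vanish}, $\Ext^k(P^{\oplus m},Q^{\oplus m})=0$ for $k\geq1$. By cohomology and base change, $\phi^{\oplus m}$ extends to a family of maps $\phi_u:P^{\oplus m}\to Q_u$, for $u$ in an open neighbourhood $W$ of $z^{\oplus m}$ in $Z_m$. After shrinking $W$, these maps are injective and their cokernels form a flat family. The cokernels define a morphism $W\to\mathcal F_m$ that sends $z^{\oplus m}$ to $z'^{\oplus m}$. Since $Z'_m$ is open in $\mathcal F_m$, we may shrink $W$ so that it maps into $Z'_m$.

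All points of $W$ then have type $(P,P_2,\dots,P_\ell)$. Since $Z_m$ is irreducible, Lemma \ref{closed} extends this to all of $Z_m$.
\end{proof}

\begin{thm}\label{fulton}
If $C(1)=1$, then $C(m)=1$ for all $m\geq1$. Moreover, there are chains $P_1,\dots,P_\ell$ with the following property. For any $m$ and general $y\in Y_m$, set $V^{(\ell)}=\uE_y$ and
\begin{equation}\label{algorithm}
V^{(j-1)}=\bigcap_{\psi\in\Hom(V^{(j)},P_j)}\ker\psi,\qquad j=\ell,\dots,1.
\end{equation}
Then $V^{(0)}$ is the flag of subbundles of the unique curve counted by $C(m)$.
\end{thm}
\begin{proof}
Fix $y_0\in U$. By Eq.~\eqref{perp}, the point $z_0=(y_0,S_{y_0})$ lies in $\mathcal B$. Let $Z$ be its component, and let $(P_1,\dots,P_\ell)$ be given by Proposition \ref{key}. Since $S_{y_0}^{\oplus m}\perp Q_{y_0}^{\oplus m}$, the map $X_m\to Y_m$ is \'etale at $z_0^{\oplus m}$. As $X_m$ is irreducible, this map is dominant and generically finite.

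Let $W\subset Z_m$ be the set of pairs $(y,V)$ with $\Hom(V,P_j)=0$ for all $j$. It is open in $X_m$, and it contains $z_0^{\oplus m}$ by Eq.~\eqref{SP}. Its complement in $X_m$ has dimension less than $\dim Y_m$. Hence, for general $y$, the whole fibre of $X_m$ over $y$ lies in $W\cap X_m^\circ$.

Let $V$ be any point of this fibre, and take a filtration \eqref{type} of $\uE_y/V$. We claim that
\[
V\subset V^{(j)}\quad\text{and}\quad V^{(j)}/V\subset Q^{(j)}\qquad(0\leq j\leq\ell).
\]
This is clear for $j=\ell$. Suppose that it holds for some $j\geq1$. Every map $V^{(j)}\to P_j$ kills $V$, so $V\subset V^{(j-1)}$. By definition $V^{(j-1)}$ is killed by the composite $V^{(j)}\to Q^{(j)}\to P_j^{\oplus m}$, so $V^{(j-1)}/V\subset Q^{(j-1)}$. This proves the claim.

The case $j=0$ gives $V=V^{(0)}$. Since $V^{(0)}$ was defined without reference to $V$, the fibre has exactly one point.
\end{proof}

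\begin{example}
Take $n=N=3$, the words $012,\,012,\,120$, the points $0,\infty,1$ and the degree $d=(1,1)$. Here $C(1)=1$. For general $m$, the first two conditions prescribe $f(0)=(H_1\subset H_1\oplus H_2)$ and $f(\infty)=(H_3\subset H_2\oplus H_3)$, where $\C^{3m}=H_1\oplus H_2\oplus H_3$. The third requires $f(1)_1\subset H$ for a general subspace $H$ of codimension $m$. The space $H\cap(H_1\oplus H_3)$ is the graph of an isomorphism $g:H_1\to H_3$. The unique curve is
\[
f(x)=\big(\operatorname{graph}(xg)\subset\operatorname{graph}(xg)\oplus H_2\big),
\]
with the same formula for all $m$.
\end{example}

\begin{remark}
For $n=2$ and $d=0$, the equality $C(m)=1$ follows by applying the theorem of \cite{KTW} first to rows and then to columns.
\end{remark}

\section{Extreme points and the converse}\label{sec:extreme}

We no longer assume that $C(1)=1$. Let $\Pi_m\subset K_0(\X)^{n-1}$ be the set of classes of subchains that occur in $\uE_y$ for every $y\in Y_m$. Each class occurs on a closed subset of $Y_m$, and there are countably many classes. So for very general $y$, the set $\Pi_m$ consists of exactly the classes of the subchains of $\uE_y$. Convex hulls are taken in $K_0(\X)^{n-1}\otimes\mathbb R$.

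\begin{lem}\label{scale}
$\conv\Pi_m=m\conv\Pi_1$.
\end{lem}
\begin{proof}
Let $\alpha\in\Pi_1$. By generic smoothness and Lemma \ref{smooth}(i), some $(y,V)\in\mathcal F_1$ of class $\alpha$ has $\Ext^1(V,Q)=0$. The same vanishing holds at $(y,V)^{\oplus m}$, so $\pi$ is smooth there. The class $m\alpha$ thus occurs over a dense subset of $Y_m$, and $m\alpha\in\Pi_m$.

Conversely, let $\alpha\in\Pi_m$, and let $y\in Y_1$ be very general. The torus $(\C^*)^m$ acts on the nonempty projective scheme of subchains of $\uE_y^{\oplus m}$ of class $\alpha$. It has a fixed point, which is a direct sum of $m$ subchains of $\uE_y$. Hence $\alpha$ is a sum of $m$ elements of $\Pi_1$.
\end{proof}

\begin{thm}\label{extreme}
The following are equivalent:
\begin{enumerate}
\item[(1)] $C(1)=1$;
\item[(2)] $C(m)=1$ for all $m\geq1$;
\item[(3)] $C(m)=1$ for some $m\geq1$;
\item[(4)] $\gamma$ is an extreme point of $\conv\Pi_1$.
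\end{enumerate}
\end{thm}
\begin{proof}
Theorem \ref{fulton} gives (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is trivial.

Assume (3). Then $m\gamma\in\Pi_m$, and by Lemma \ref{scale} it suffices to show that $m\gamma$ is extreme in $\conv\Pi_m$. If it is not, then it is a rational convex combination of other points of $\Pi_m$. That is,
\[
r\,m\gamma=\alpha_1+\dots+\alpha_r,\qquad\alpha_j\in\Pi_m\setminus\{m\gamma\}.
\]
Theorem \ref{fulton}, applied to the words $w^a[m]$ and the degree $md$, gives $C(rm)=1$. So $X_{rm}\to Y_{rm}$ is birational, and its fibres are connected by Zariski's main theorem.

Take a general $y\in Y_m$, and let $V\subset\uE_y$ be the subchain of class $m\gamma$. Then $\Hom(V,Q)=0$, so $V^{\oplus r}$ is an isolated point of the fibre over $y^{\oplus r}$. It is therefore the only point. But $\uE_y$ has subchains $V^j$ of class $\alpha_j$, and $V^1\oplus\dots\oplus V^r$ is a different point of that fibre. This contradiction proves (4).

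Assume (4). An extreme point of the convex hull of a set belongs to the set, so $\gamma\in\Pi_1$. Let $y\in Y_1$ be very general, and suppose that $V\neq V'$ are subchains of $\uE_y$ of class $\gamma$. Then
\begin{equation}\label{meetjoin}
[V\cap V']+[V+V']=2\gamma ,
\end{equation}
and both classes on the left lie in $\Pi_1$. They differ from $\gamma$, since a nonzero sheaf has nonzero class. This contradicts (4). So the fibre of $X_1$ over $y$ is one point, and $C(1)=1$.
\end{proof}

\begin{cor}\label{growth}
If $C(1)\geq2$, then $C(m)>C(1)^m$ for all $m\geq2$.
\end{cor}
\begin{proof}
The pairs $\big((y,V),z'\big)\in X_1\times X_1$ with $\Hom(V,Q_{z'})=0$ form an open set. It is nonempty, as it meets the diagonal, so it contains the general fibre of $X_1\times X_1\to Y_1\times Y_1$.

Take $(y_1,\dots,y_m)\in Y_1^m$ very general. Choosing one solution over each $y_j$ and taking the direct sum gives $C(1)^m$ points of $X_m$ over $y_1\oplus\dots\oplus y_m$, and $\pi$ is \'etale at each of them. The two classes in Eq.~\eqref{meetjoin} give a further point of this fibre: use one of them over $y_1$, the other over $y_2$, and $\gamma$ over the remaining $y_j$. So the fibre has more than $C(1)^m$ connected components. Since $Y_m$ is normal, Stein factorization shows that the number of connected components is at most the degree $C(m)$.
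\end{proof}

\begin{example}
For four copies of the word $1010$ and $d=0$, the number $C(1)=2$ counts the lines meeting four general lines in $\mathbb P^3$. The solutions counted by $C(m)$ correspond to the $m$-dimensional invariant subspaces of a general endomorphism of $\C^{2m}$. Hence $C(m)=\binom{2m}{m}$.
\end{example}

\appendix
\section{Quantum cohomology, parabolic sheaves and moduli of modules}

This appendix states the standard results used above.

\medskip\noindent
\textbf{(A1)} The space of maps of a given effective degree $d$ from $\mathbb P^1$ to a flag variety $F$ is smooth and irreducible, of dimension $\dim F+\int_dc_1(T_F)$ \cite{FP,Th}. The coefficient of $q^d[\mathrm{pt}]$ in a quantum product of $s\geq3$ Schubert classes vanishes unless their codimensions add up to this dimension. In that case it is the number of maps sending $s$ fixed distinct points into general translates of the corresponding Schubert cells \cite{CF,FP}.

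\medskip\noindent
\textbf{(A2)} Coherent sheaves on the weighted projective line $\X$ have finite dimensional $\Hom$ and $\Ext^1$, and $\Ext^{\geq2}=0$. The group $K_0(\X)$ is free of finite rank, and every sheaf is the direct sum of a vector bundle and a torsion sheaf \cite{GL}.

A vector bundle on $\X$ is a vector bundle on $\mathbb P^1$ with a filtration $0=F_0\subseteq\dots\subseteq F_N$ of the fibre at each $x_a$. Morphisms preserve the filtrations, and subbundles carry the induced ones. The class of a bundle is equivalent to its rank, its underlying degree and the dimensions of the $F_p$.

Torsion sheaves at a point are nilpotent representations of a cyclic quiver, which has $N$ vertices at each $x_a$ and one vertex elsewhere. On sheaves that omit one of the simple objects, the Euler form is that of a quiver of type A, so it is positive definite. For a nonzero bundle $G$ and any point, some simple sheaf $T$ at that point has $\Ext^1(T,G)\neq0$.

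\medskip\noindent
\textbf{(A3)} The curve $\X$ is a root stack over $\mathbb P^1$. Its relative Quot schemes of quotients of a fixed class are projective \cite{OS}. The flag schemes are closed subschemes of products of these.

\medskip\noindent
\textbf{(A4)} There is a tilting bundle $\mathcal T$ on $\X$ that is a direct sum of line bundles, one of which is $\mathcal O$. Its endomorphism algebra $\Lambda$ is given by an acyclic quiver with relations. The functor $R\Hom(\mathcal T,-)$ is an equivalence from the bounded derived category of coherent sheaves to that of finite dimensional $\Lambda$-modules. It identifies the sheaves $G$ satisfying $\Ext^1(\mathcal T,G)=0$ with a torsion-free class of modules, which in particular is closed under submodules. The same holds for any twist of $\mathcal T$ by a line bundle \cite{GL,HRS}.

\medskip\noindent
\textbf{(A5)} Let $A$ be given by an acyclic quiver with relations, and let $\theta(M)=\sum_v\theta_v\dim M_v$. A module $M$ is \emph{semistable} if $\theta(M)=0$ and $\theta\leq0$ on its submodules. The following is due to King \cite{King}, who uses the opposite sign.

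Semistable modules form an abelian category of finite length, whose simple objects are called \emph{stable}. For each dimension vector there is a projective moduli space whose points correspond to multisets of stable factors. A family $\mathsf M$ of semistable modules defines a morphism to this space, and under it a very ample line bundle pulls back to a positive power of $\bigotimes_v(\det\mathsf M_v)^{-\theta_v}$. In such a family, the locus of modules isomorphic to a given direct sum of stable modules is closed.

\begin{thebibliography}{99}

\bibitem{B07} P. Belkale, \emph{Geometric proof of a conjecture of Fulton}, Adv. Math. 216 (2007).

\bibitem{BK} P. Belkale and S. Kumar, \emph{The multiplicative eigenvalue problem and deformed quantum cohomology}, Adv. Math. 288 (2016).

\bibitem{BKR} P. Belkale, S. Kumar and N. Ressayre, \emph{A generalization of Fulton's conjecture for arbitrary groups}, Math. Ann. 354 (2012).

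\bibitem{BCDLT} H. Bercovici, B. Collins, K. Dykema, W. S. Li and D. Timotin, \emph{Intersections of Schubert varieties and eigenvalue inequalities in an arbitrary finite factor}, J. Funct. Anal. 258 (2010).

\bibitem{CF} I. Ciocan-Fontanine, \emph{On quantum cohomology rings of partial flag varieties}, Duke Math. J. 98 (1999).

\bibitem{DW} H. Derksen and J. Weyman, \emph{The combinatorics of quiver representations}, Ann. Inst. Fourier 61 (2011).

\bibitem{Fei} J. Fei, \emph{Combinatorics of $F$-polynomials}, Int. Math. Res. Not. (2023).

\bibitem{FP} W. Fulton and R. Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

\bibitem{GL} W. Geigle and H. Lenzing, \emph{A class of weighted projective curves arising in representation theory of finite dimensional algebras}, Lecture Notes in Math. 1273 (1987).

\bibitem{GK} V. Gorbounov and C. Korff, \emph{Quantum integrability and generalised quantum Schubert calculus}, Adv. Math. 313 (2017).

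\bibitem{GoK} P. B. Gothen and A. D. King, \emph{Homological algebra of twisted quiver bundles}, J. London Math. Soc. 71 (2005).

\bibitem{Guo} J. Guo, \emph{Quantum integrable model for the quantum cohomology/K-theory of flag varieties and the double $\beta$-Grothendieck polynomials}, arXiv:2502.03768.

\bibitem{HRS} D. Happel, I. Reiten and S. O. Smal\o, \emph{Tilting in abelian categories and quasitilted algebras}, Mem. Amer. Math. Soc. 120 (1996).

\bibitem{HY} R. Hodges and H. Yin, \emph{The weight of three flags}, arXiv:2612.45309.

\bibitem{King} A. D. King, \emph{Moduli of representations of finite dimensional algebras}, Quart. J. Math. 45 (1994).

\bibitem{KP} A. Knutson and K. Purbhoo, \emph{Product and puzzle formulae for $GL_n$ Belkale--Kumar coefficients}, arXiv:1008.4979.

\bibitem{KTW} A. Knutson, T. Tao and C. Woodward, \emph{The honeycomb model of $GL_n(\C)$ tensor products II: puzzles determine facets of the Littlewood--Richardson cone}, J. Amer. Math. Soc. 17 (2004).

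\bibitem{Lam} T. Lam, \emph{A combinatorial rule for Schubert multiplication}, arXiv:2612.22673.

\bibitem{OS} M. Olsson and J. Starr, \emph{Quot functors for Deligne--Mumford stacks}, Comm. Algebra 31 (2003).

\bibitem{PR} I. Pak and C. Robichaux, \emph{Saturation property fails for Schubert coefficients}, arXiv:2601.04182.

\bibitem{R11} N. Ressayre, \emph{A short geometric proof of a conjecture of Fulton}, Enseign. Math. 57 (2011).

\bibitem{Th} J. F. Thomsen, \emph{Irreducibility of $\overline M_{0,n}(G/P,\beta)$}, Internat. J. Math. 9 (1998).

\end{thebibliography}

\end{document}
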